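\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\EE}{\mathcal{E}}

\begin{document}
\title[Positive bound states]{Positive bound states of potentials with Coulomb decay. A complete description}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{34L40, 34L15, 42A75}
\keywords{Embedded eigenvalues, Wigner--von Neumann potentials, Pr\"ufer variables}

\begin{abstract}
We determine which sets can be the positive point spectrum of a one-dimensional Schr\"odinger operator whose potential is $O(1/x)$. They are precisely the sets of positive numbers with a finite sum. For each such set we give a variational formula for the infimum of the constants $C$ for which it is produced by a potential with $|V(x)|\le C/x$. The formula shows that the constant in the Kiselev--Last--Simon bound $\sum E_n\le C^2/2$ is optimal, although a single eigenvalue cannot exceed $4C^2/\pi^2$. The proofs combine averaging of the Pr\"ufer equations, a duality argument from control theory, and a construction of bounded functions whose main Fourier coefficients are proportional to their frequencies.
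\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with square integrable solutions of the Schr\"odinger equation
\begin{equation}\label{SE}
-y''+V(x)y=Ey,\qquad x\ge0,\quad E>0,
\end{equation}
where $V$ is real, continuous, and has \emph{Coulomb decay}:
\begin{equation}\label{Coulomb}
\|V\|_*:=\limsup_{x\to\infty}x|V(x)|<\infty .
\end{equation}
Let $\EE(V)$ be the set of $E>0$ for which (\ref{SE}) has a nonzero solution in $L^2(0,\infty)$. Under the appropriate boundary condition at $0$, each such $E$ is an eigenvalue embedded in the continuous spectrum. The first example with $\EE(V)\neq\emptyset$ was found in 1929 by von Neumann and Wigner \cite{vNW}.

The rate (\ref{Coulomb}) is the critical one. If $V=o(1/x)$, then $\EE(V)$ is empty (see Kato \cite{Kato} and the book \cite{EK}). If $x|V(x)|$ is allowed to grow, however slowly, then any countable set of positive numbers can be embedded. This was shown in 1986 by Naboko \cite{Naboko} under a rational independence assumption, and in 1997 by Simon \cite{Simon} in general. At the critical rate itself there is no singular continuous spectrum, by a theorem of Kiselev \cite{Kiselev}. What remains is to describe the eigenvalues.

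For one eigenvalue the answer is known: $E\le4\|V\|_*^2/\pi^2$, and the constant is sharp (see Atkinson--Everitt \cite{AE} and Liu \cite{Liu}). For many eigenvalues there is a gap. Simon's construction embeds a prescribed set $\Lambda$ with a potential satisfying (\ref{Coulomb}) provided that
\begin{equation}\label{Simon cond}
\sum_{E\in\Lambda}\sqrt E<\infty ,
\end{equation}
while Kiselev, Last and Simon \cite{KLS} proved in 1998 that always
\begin{equation}\label{KLS}
\sum_{E\in\EE(V)}E\le\frac12\|V\|_*^2 .
\end{equation}
Remling \cite{Remling} then showed that the power of $E$ in (\ref{KLS}) cannot be lowered. The energies in his examples, however, are selected in the course of the construction. To our knowledge, two questions have stayed open. Which sets violating (\ref{Simon cond}) can actually be embedded? And is $1/2$ the right constant in (\ref{KLS}), given that one eigenvalue only reaches $4/\pi^2$?

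We answer both. \emph{Every} set with a finite sum equals $\EE(V)$ for a smooth $V=O(1/x)$, with arbitrarily prescribed boundary conditions, and the constant $1/2$ cannot be improved. Both facts come from an exact formula for
\begin{equation}\label{cost}
c(\Lambda):=\inf\{\|V\|_*:\ \Lambda\subset\EE(V)\}.
\end{equation}
This quantity turns out to be sensitive to arithmetic. If the numbers $\sqrt E$ are rationally independent, then $c(\Lambda)^2/\sum E$ lies between $\pi^2/4$ and $\pi$, and both bounds are sharp. Sets that nearly saturate (\ref{KLS}) must therefore satisfy integer relations. The precise statements need some notation and are given in Section \ref{main}.

Our starting point, as in \cite{KLS}, is the Pr\"ufer transformation. On the scale $\log x$ it turns (\ref{SE}) into a control system on a torus. Its optimal decay rate is given by an inf-max expression of the kind known for Ma\~n\'e's critical value, and our proof of this adapts an argument of Contreras, Iturriaga, Paternain and Paternain \cite{CIPP}. The potential is then assembled block by block, with more and more energies brought under control. Inductive constructions of this type were used in \cite{Naboko}, \cite{Simon}, and by Jitomirskaya and Liu \cite{JL}. The passage from $\sum\sqrt E$ to $\sum E$ rests on Khinchin's inequality, much as in the theorem of de Leeuw, Kahane and Katznelson \cite{dLKK} on the size of Fourier coefficients of continuous functions. The optimality of $1/2$ requires a separate construction, given in Subsection \ref{profile}.

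\section{Our tools}

\subsection{Pr\"ufer variables}

Let $y$ be a nonzero real solution of (\ref{SE}) with $E=k^2$, $k>0$. Write $y=R\sin\theta$, $y'=kR\cos\theta$ with $R>0$, and put
\[
\varphi=2\theta-2kx,\qquad\rho=\log R^2 .
\]
The equations $\theta'=k-k^{-1}V\sin^2\theta$ and $\rho'=k^{-1}V\sin2\theta$ combine into
\begin{equation}\label{Prufer}
k(\varphi'+i\rho')=V(x)\left(e^{i(2kx+\varphi)}-1\right).
\end{equation}

\begin{lemma}\label{L2}
Suppose that $\|V\|_*<\infty$.
\begin{enumerate}
\item If $y\in L^2$, then $\rho(x)+\log x\to-\infty$.
\item If $\limsup\rho(x)/\log x<-1$, then $y\in L^2$.
\item If $\rho(x)=o(\log x)$ for one solution, then $k^2\notin\EE(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y\in L^2$, then $y''\in L^2$ because $V$ is bounded. Hence $y'$ and $R$ are in $L^2$. Since $\rho'=O(1/x)$, we get $xR(x)^2\le\mathrm{const}\int_x^{2x}R^2\to0$. This proves (1), and (2) is clear. In (3), constancy of the Wronskian shows that the amplitude $\widetilde R$ of any solution independent of $y$ satisfies $R\widetilde R\ge\mathrm{const}>0$. Thus every nonzero real solution has amplitude at least $x^{-o(1)}$, and (1) applies.
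\end{proof}

\subsection{Mean values}

For a uniformly almost periodic function $f$ on $\R$, let $\M f$ denote its mean value and let $\widehat f(\omega)=\M[fe^{-i\omega x}]$. Trigonometric polynomials may have arbitrary real frequencies. If $g$ is a real trigonometric polynomial and $\varepsilon>0$, the Weierstrass theorem gives an odd polynomial $P$ with
\begin{equation}\label{sign}
|P(g)|\le1,\qquad\M[gP(g)]\ge\M|g|-\varepsilon .
\end{equation}

We use two sharp forms of Khinchin's inequality. Let $a=(a_j)$ be a finite real vector with Euclidean norm $|a|$. If $\epsilon_j$ are independent uniform random signs and $\varphi_j$ are independent and uniform on $\T=\R/2\pi\mathbb Z$, then
\begin{equation}\label{Khinchin}
\Ex\Big|\sum a_j\epsilon_j\Big|\ge\frac{|a|}{\sqrt2},\qquad
\Ex\Big|\sum a_je^{i\varphi_j}\Big|\ge\frac{\sqrt\pi}{2}|a| .
\end{equation}
The first is due to Szarek \cite{Szarek} and the second to Sawa \cite{Sawa}.

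Let $F\subset(0,\infty)$ be finite. For $\lambda\in[0,\infty)^F$, $\varphi\in\T^F$ and $p\in\R^F$ set
\[
g_{\lambda,\varphi,p}(x)=\sum_{k\in F}\Big\{\lambda_k\sin(2kx+\varphi_k)+\frac{p_k}{k}\big(\cos(2kx+\varphi_k)-1\big)\Big\}.
\]
Our central object is
\begin{equation}\label{h}
h_F(\lambda)=\inf_{u\in C^1(\T^F)}\ \max_{\varphi\in\T^F}\ \M\big|g_{\lambda,\varphi,\nabla u(\varphi)}\big| ,
\end{equation}
where $u$ is real. By an \emph{odd relation} we mean a finite identity $\sum n_kk=0$ with integers $n_k$ whose sum is odd.

\begin{lemma}\label{on h}
The function $h_F$ has the following properties.
\begin{enumerate}
\item If $f$ is real and uniformly almost periodic, $|f|\le1$ and $\M f=0$, then
\[
h_F(\lambda)\ge\sum_{k\in F}\lambda_k|\widehat f(2k)| .
\]
\item $\dfrac{\sqrt2}{\pi}|\lambda|\le h_F(\lambda)\le\dfrac{|\lambda|}{\sqrt2}$.
\item If $F$ has no odd relations, then
\[
h_F(\lambda)=\max_\varphi\M|g_{\lambda,\varphi,0}|\ge|\lambda|/\sqrt\pi .
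\]
\item If $F$ is rationally independent, then $h_F(\lambda)=\frac2\pi\Ex\left|\sum\lambda_ke^{i\varphi_k}\right|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\beta_k$ so that $\M[fe^{i(2kx+\beta_k)}]=i|\widehat f(2k)|$. Then for every $p$
\[
\M|g_{\lambda,\beta,p}|\ge\M[fg_{\lambda,\beta,p}]=\sum\lambda_k|\widehat f(2k)|,
\]
which gives (1). Taking $u=0$ in (\ref{h}) and using Parseval's identity, we have
\begin{equation}\label{u=0}
h_F(\lambda)\le\max_\varphi\M|g_{\lambda,\varphi,0}|\le|\lambda|/\sqrt2 .
\end{equation}

Suppose that all odd powers of $g=g_{\lambda,\varphi,0}$ have mean zero. Then $f=P(g)$ from (\ref{sign}) is admissible in (1), and $\M[fg]\le\sum\lambda_k|\widehat f(2k)|$. Therefore
\begin{equation}\label{odd powers}
h_F(\lambda)\ge\M|g_{\lambda,\varphi,0}| .
\end{equation}
This applies when all $\varphi_k\in\{0,\pi\}$, since $g$ is then an odd function. Averaging over these choices, we obtain from (\ref{Khinchin}) and the Cauchy--Schwarz inequality, for $\lambda\neq0$,
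\begin{align*}
h_F(\lambda)&\ge\frac1{\sqrt2}\M\Big(\sum\lambda_k^2\sin^22kx\Big)^{1/2}\\
&\ge\frac{1}{\sqrt2|\lambda|}\sum\lambda_k^2\,\M|\sin2kx|=\frac{\sqrt2}{\pi}|\lambda| .
\end{align*}
This completes (2).

If there are no odd relations, an odd power of $g_{\lambda,\varphi,0}$ has no constant term. So (\ref{odd powers}) holds for all $\varphi$, and with (\ref{u=0}) it gives the equality in (3). The average of $\M|g_{\lambda,\varphi,0}|$ over $\varphi$ is
\[
\Ex\Big|\operatorname{Im}\sum\lambda_ke^{i\varphi_k}\Big|=\frac2\pi\Ex\Big|\sum\lambda_ke^{i\varphi_k}\Big|,
\]
by rotation invariance, and (\ref{Khinchin}) gives the inequality in (3). In case (4), the Kronecker--Weyl theorem shows that $\M|g_{\lambda,\varphi,0}|$ equals this average for every $\varphi$.
\end{proof}

\subsection{The averaged system}

Fix $C>0$. A \emph{control} of duration $S$ is a function
\[
f(x,s)=b_0(s)+2\operatorname{Re}\sum_{\nu\in K}b_\nu(s)e^{2i\nu x},\qquad x\in\R,\quad0\le s\le S,
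\]
with $|f|\le C$. Here $K\subset(0,\infty)$ is a finite set of \emph{wave numbers}, $b_0$ is real, and the coefficients are piecewise smooth. We put $b_k=0$ for positive $k\notin K$. The control is \emph{smooth} if its coefficients belong to $C_c^\infty(0,S)$. Controls can be concatenated.

For each $k>0$ a control drives the \emph{averaged system}
\begin{equation}\label{averaged}
k(\dot\Phi_k+i\dot\Gamma_k)=\M\left[f(\cdot,s)\left(e^{i(2kx+\Phi_k)}-1\right)\right]=\overline{b_k}\,e^{i\Phi_k}-b_0,
\end{equation}
with $\Gamma_k(0)=0$. Note that $|\dot\Gamma_k|\le C/k$.

\begin{lemma}\label{steer}
\begin{enumerate}
\item Let $K$ be finite and let $\varphi,\varphi'\in\T^K$ differ by at most $\delta\in(0,\pi]$ in each coordinate. For each $L\ge4\delta C^{-1}\sum_{\nu\in K}\nu$ there is a smooth control of duration $L$, with wave numbers in $K$, which moves $(\Phi_\nu)_{\nu\in K}$ from $\varphi$ to $\varphi'$ and keeps all $\Gamma_\nu$, $\nu\in K$, equal to zero. For fixed $K$ and $L$, the coefficients are bounded in $C^1$ uniformly in $\varphi,\varphi'$.
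\item For every control of duration $S$ and every $k>0$ there is an initial phase $\Phi_k(0)$ for which $\Gamma_k(S)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\chi$ with $\chi(0)=0$, $\chi(1)=1$, $\chi'\in C_c^\infty(0,1)$ and $0\le\chi'\le2$. Using representatives with $|\varphi_\nu'-\varphi_\nu|\le\delta$, put
\[
\Phi_\nu(s)=\varphi_\nu+\chi(s/L)(\varphi'_\nu-\varphi_\nu),\qquad b_\nu=\nu\dot\Phi_\nu e^{i\Phi_\nu},\qquad b_0=0 .
\]
Then (\ref{averaged}) holds with $\Gamma_\nu=0$, and $|f|\le4\delta L^{-1}\sum\nu\le C$. This proves (1).

Differentiating (\ref{averaged}) with respect to the initial phase gives
\[
\partial\Phi_k(S)/\partial\Phi_k(0)=e^{-\Gamma_k(S)} .
\]
Increasing $\Phi_k(0)$ by $2\pi$ increases $\Phi_k(S)$ by $2\pi$, so this derivative equals $1$ somewhere. This proves (2).
\end{proof}

We call the controls in part (1) \emph{steering controls}.

\begin{lemma}\label{averaging}
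Consider a family of smooth controls with a common duration $S$, wave numbers in a fixed finite set $K$, and coefficients bounded in $C^1$. Let $k_0>0$. There is $A\ge1$ with the following property. Suppose that $a\ge1$, that $f$ belongs to the family, and that
\begin{equation}\label{block}
V(x)=x^{-1}f(x,\log(x/a)),\qquad a\le x\le ae^S .
\end{equation}
Let $\varphi,\rho$ be the Pr\"ufer variables of any nonzero real solution at energy $k^2$.
\begin{enumerate}
\item If $k\in K$ and $\Phi_k(0)=\varphi(a)$, then $|\rho(ae^S)-\rho(a)-\Gamma_k(S)|\le A/a$.
\item If $k\ge k_0$, $k\notin K$ and $a\le x_1\le x_2\le ae^S$, then
\[
|\rho(x_2)-\rho(x_1)|\le\frac{A}{x_1\min\{1,\operatorname{dist}(k,K)\}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The right-hand side of (\ref{Prufer}) is a finite sum of terms $w(x)e^{i\mu x}$ with $\mu\in\{0,\pm2\nu,2k,2(k\pm\nu)\}$, $\nu\in K$. Each $w$ is, up to sign, the product of $x^{-1}$, a coefficient of $f$ or its conjugate, and either $1$ or $e^{i\varphi}$. Since $|\varphi'|\le2C/(kx)$, we have $w=O(x^{-1})$ and $w'=O(x^{-2})$, uniformly in $a$, $f$ and the values of $k$ under consideration. For $\mu\ne0$, integration by parts gives
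\[
\int_{x_1}^{x_2}w(x)e^{i\mu x}dx=O\Big(\frac1{|\mu|x_1}\Big).
\]
The term $-V$ in (\ref{Prufer}) is real, so only $\mu=2k$ and $\mu=2(k\pm\nu)$ contribute to $\rho'$. This proves (2).

If $k\in K$, the terms with $\mu=0$ add up to $x^{-1}(\overline{b_k}e^{i\varphi}-b_0)$. Hence $\varphi(ae^s)$ and $\rho(ae^s)-\rho(a)$ satisfy the integrated form of (\ref{averaged}) with an error $O(1/a)$, uniformly on $[0,S]$. Gronwall's inequality gives (1).
\end{proof}

\section{Our potentials and an almost extremal profile}

In this section we first find a control that damps finitely many solutions at the rate predicted by $h_F$. We then assemble such controls into a potential. The last subsection is independent of the first two and prepares the proof that (\ref{KLS}) is sharp.

\subsection{A closed loop}

\begin{lemma}\label{loop}
Let $F$ be finite, let $0<\gamma_1<\gamma$, and suppose that
\begin{equation}\label{hyp}
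\gamma\sum_{k\in F}\lambda_kk\le C\,h_F(\lambda)\qquad\text{for all }\lambda\in[0,\infty)^F .
\end{equation}
Then there are a smooth control, of some duration $T>0$, and initial phases such that for all $k\in F$
\[
\Phi_k(T)=\Phi_k(0)\pmod{2\pi},\qquad\Gamma_k(T)\le-\gamma_1T .
\]
\end{lemma}

\begin{proof}
By a trajectory we mean a control together with initial phases in $\T^F$. Fix $\lambda\ne0$ and $0<\alpha<Ch_F(\lambda)$. For a trajectory of duration $S$ put
\[
J=-\sum_{k\in F}\lambda_kk\,\Gamma_k(S)-\alpha S .
\]
We claim that $J$ is not bounded above.

Suppose that it is, and let $u(\varphi)$ be the supremum of $J$ over trajectories starting at $\varphi$. By concatenation, every trajectory satisfies
\begin{equation}\label{DP}
u(\Phi(0))\ge J+u(\Phi(S)).
\end{equation}
Applied to steering controls, (\ref{DP}) shows that $u$ is Lipschitz. Let $\varphi$ be a point where $u$ is differentiable. Apply (\ref{DP}) to a control $f(x)$ that does not depend on $s$, divide by $S$, and let $S\to0$. By (\ref{averaged}) the result is
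\[
-\M\big[f\,g_{\lambda,\varphi,-\nabla u(\varphi)}\big]\le\alpha .
\]
Here $f$ is any real trigonometric polynomial with $|f|\le C$. By (\ref{sign}) and Rademacher's theorem,
\[
C\,\M\big|g_{\lambda,\varphi,-\nabla u(\varphi)}\big|\le\alpha\qquad\text{for a.e. }\varphi .
\]
The function $\M|g_{\lambda,\varphi,p}|$ is convex in $p$, and it is uniformly continuous in $\varphi$ for bounded $p$. By Jensen's inequality, mollifications of $u$ satisfy the same bound at every $\varphi$, with $\alpha+o(1)$ in place of $\alpha$. Thus $Ch_F(\lambda)\le\alpha$, a contradiction. The claim is proved.

Let $D\subset\R^F$ be the set of limits of $-\Gamma(S)/S$ along sequences of trajectories with $S\to\infty$. It is compact and nonempty. It is also convex. Indeed, by Lemma \ref{steer} any two points of $\T^F$ are joined by a steering control of a fixed duration $L$. We may therefore run copies of two long trajectories in any desired proportion, with a steering control before each copy, and the steering takes a negligible fraction of the time.

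Since $J\le\mathrm{const}\cdot S$, large values of $J$ require large $S$. Letting $\alpha\uparrow Ch_F(\lambda)$ in the claim, we get
\[
\max_{d\in D}\sum\lambda_kk\,d_k\ge Ch_F(\lambda)\ge\gamma\sum\lambda_kk\qquad\text{for all }\lambda\in[0,\infty)^F .
\]
It follows that $D$ meets $[\gamma,\infty)^F$. Otherwise a linear functional would strictly separate the two sets. Being bounded below on $[\gamma,\infty)^F$, it would have nonnegative coefficients, which we can write as $\lambda_kk$. This contradicts the last inequality.

Hence there is a trajectory with $\Gamma_k(S)<-\gamma_1(S+L)$ for all $k\in F$. Multiply its control by a smooth cutoff in $s$, with values in $[0,1]$, that vanishes near the endpoints of the pieces and equals $1$ outside a set of small measure. By Gronwall's inequality the strict inequalities persist. Finally, append a steering control of duration $L$ that returns the phases to their initial values.
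\end{proof}

\subsection{The potential}

\begin{theorem}\label{construction}
Let $\mathcal K\subset(0,\infty)$ be nonempty and at most countable. Suppose that (\ref{hyp}) holds, with the same $C$ and $\gamma>1$, for every finite $F\subset\mathcal K$. For each $k\in\mathcal K$ prescribe nonzero real Cauchy data at $x=0$. Then there is a real $V\in C^\infty[0,\infty)$, vanishing near $0$, such that
\[
|V(x)|\le C/x,\qquad\EE(V)=\{k^2:k\in\mathcal K\},
\]
and the solutions with the prescribed data are square integrable.
\end{theorem}

\begin{proof}
Fix $1<\gamma_0<\gamma_1<\gamma$ and nonempty finite sets $F_1\subset F_2\subset\cdots$ with union $\mathcal K$. Lemma \ref{loop} provides a closed loop for each $F_n$. Choose finite sets $K_1\subset K_2\subset\cdots$ such that $K_n$ contains $F_n$ and the wave numbers of the $n$th loop. Let $L_n=4\pi C^{-1}\sum_{\nu\in K_n}\nu$.

Let $f_n$ be the $n$th loop repeated many times, let $T_n$ be its duration, and put $S_n=L_n+T_n$. We take enough repetitions to have
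\[
S_n\ge n,\qquad\gamma_1T_n\ge\gamma_0S_n+1 .
\]
Define $\beta^n\in\T^{K_n}$ as follows. For $k\in F_n$, $\beta^n_k$ is the initial phase of the loop. For $k\in K_n\setminus F_n$, it is the phase that Lemma \ref{steer}(2) gives for $f_n$.

A \emph{block of type $n$} consists of a steering control of duration $L_n$, leading from a given point of $\T^{K_n}$ to $\beta^n$, followed by $f_n$. The averaged system started at that point satisfies
\begin{equation}\label{gain}
\begin{aligned}
\Gamma_k(S_n)&\le-\gamma_0S_n-1,&&k\in F_n,\\
\Gamma_k(S_n)&=0,&&k\in K_n\setminus F_n .
\end{aligned}
\end{equation}
Let $A_n$ be the constant of Lemma \ref{averaging} for the blocks of type $n$ and $k_0=1/n$. All these objects are chosen before $V$.

For $k\in\mathcal K$, let $\varphi_k,\rho_k$ refer to the solution with the prescribed data. For $k\in\bigcup K_n\setminus\mathcal K$, let them refer to the solution with $y(0)=0$, $y'(0)=1$. Put $V=0$ on $[0,X_1]$ and fill each interval $[X_n,X_{n+1}]$ with consecutive blocks of type $n$. That is, once $V$ is defined up to a point $a$, we continue it by (\ref{block}), using the block that starts from the actual phases $(\varphi_k(a))_{k\in K_n}$. The resulting $V$ is smooth and $|V|\le C/x$.

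We are free to choose $X_1$ and the number of blocks of each type. We take them so large that, with $Y_n=X_{n+1}^{1/n}$,
\begin{equation}\label{growth}
X_n\ge A_n,\qquad\log X_n\ge nS_n,\qquad Y_n\ge X_n,
\end{equation}
and distinct points of $K_{n+1}$ are more than $2/Y_n$ apart. There are three kinds of energies to examine.

Let $k\in\mathcal K$. For large $n$ we have $k\in F_n$. By (\ref{gain}) and Lemma \ref{averaging}(1), each block of type $n$ then lowers $\rho_k$ by at least $\gamma_0S_n$, while it raises $\log x$ by $S_n$. Inside a block $\rho_k$ varies by at most $CS_n/k$, and $S_n\le n^{-1}\log x$ by (\ref{growth}). Hence $\limsup\rho_k(x)/\log x\le-\gamma_0$, and the solution is in $L^2$.

Let $k\in\bigcup K_n\setminus\mathcal K$. For large $n$, each block of type $n$ changes $\rho_k$ by at most $1\le S_n/n$. So $\rho_k(x)=o(\log x)$, and $k^2\notin\EE(V)$ by Lemma \ref{L2}(3).

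Finally, let $k\notin\bigcup K_n$, and let $\nu_n$ be a point of $K_n$ nearest to $k$. Then $|k-\nu_n|\ge1/Y_n$ for infinitely many $n$. Indeed, otherwise $|\nu_n-\nu_{n+1}|<2/Y_n$ for all large $n$, because $Y_{n+1}\ge Y_n$. The sequence $\nu_n$ would be eventually constant and would converge to $k$, which is impossible.

Take such an $n\ge\max\{2,1/k\}$ and any nonzero real solution at energy $k^2$. Sum the estimate of Lemma \ref{averaging}(2) over the blocks that meet $[Y_n^2,X_{n+1}]$. Their endpoints grow at least by the factor $e$, so
\[
|\rho(X_{n+1})-\rho(Y_n^2)|\le3A_n/Y_n\le3 .
\]
On $[X_1,Y_n^2]$ we use $|\rho'|\le C/(kx)$. Altogether,
\[
|\rho(X_{n+1})|\le|\rho(0)|+3+\frac{2C}{kn}\log X_{n+1}
\]
for infinitely many $n$. By Lemma \ref{L2}(1), the solution is not in $L^2$.
\end{proof}

\subsection{An almost extremal profile}\label{profile}

To approach equality in (\ref{KLS}) we need a function of modulus close to $1$ whose significant Fourier coefficients are proportional to their frequencies. The square wave, which is optimal for one eigenvalue, will not do, since its harmonics decrease. Our plan is to split each spectral line into many weaker ones, choosing their number separately for each line. This can be done if the lines come from pairwise non-proportional frequencies on a torus.

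\begin{lemma}\label{majority}
For every $\varepsilon>0$ there are $d$, a continuous $G:\T^d\to[-1,1]$ with mean zero, and a finite set $\Sigma\subset\mathbb Z^d\setminus\{0\}$ of pairwise non-proportional vectors, such that $\widehat G\ne0$ on $\Sigma$ and
\[
\sum_{\xi\in\Sigma}|\widehat G(\xi)|^2>\frac12-\varepsilon .
\]
\end{lemma}

\begin{proof}
We may assume $\varepsilon<1/2$. Let $Z$ be a standard Gaussian variable and let $Z_d(\theta)=\sqrt{2/d}\sum_{j=1}^d\cos\theta_j$ on $\T^d$ with normalized measure. Choose an odd continuous $\sigma:\R\to[-1,1]$ with $\Ex\sigma(Z)^2>1-\varepsilon$, and a polynomial $Q$ with $\Ex(\sigma(Z)-Q(Z))^2<\varepsilon$. Put $G=\sigma(Z_d)$. Shifting every $\theta_j$ by $\pi$ changes the sign of $G$, so $G$ has mean zero. As $d\to\infty$, $Z_d$ converges to $Z$ in distribution, and each of its moments stays bounded. Therefore
\begin{equation}\label{CLT}
\lim\|G\|_2^2>1-\varepsilon,\qquad\lim\|G-Q(Z_d)\|_2^2<\varepsilon .
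\end{equation}

Let $\Pi$ be the orthogonal projection onto the frequencies outside $\{0,\pm1\}^d$. We claim that $\|\Pi Z_d^m\|_2^2=O(1/d)$ for each fixed $m$. The Fourier coefficient of $Z_d^m$ at $\xi$ is $(2d)^{-m/2}$ times the number of nearest neighbor walks of length $m$ from $0$ to $\xi$. Let $r=\sum|\xi_j|\le m$. Such a walk uses at most $(m-r)/2$ coordinates outside the support of $\xi$. So there are $O(d^{(m-r)/2})$ walks, and the coefficient is $O(d^{-r/2})$. If some $|\xi_j|\ge2$, the support of $\xi$ has at most $r-1$ elements, and there are $O(d^{r-1})$ such $\xi$. The claim follows.

Thus $\|\Pi Q(Z_d)\|_2\to0$. By (\ref{CLT}), for large $d$,
\[
\sum_{\xi\in\{0,\pm1\}^d}|\widehat G(\xi)|^2>1-2\varepsilon .
\]
Form $\Sigma$ by taking one vector from each pair $\pm\xi\in\{0,\pm1\}^d$ with $\widehat G(\xi)\neq0$.
\end{proof}

\begin{theorem}\label{flat}
For every $\varepsilon>0$ there are a continuous quasi-periodic $f:\R\to[-1,1]$ with $\M f=0$ and a finite set $\mathcal K\subset(0,\infty)$ such that
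\[
|\widehat f(2k)|\ge k\quad(k\in\mathcal K),\qquad\sum_{k\in\mathcal K}k^2>\frac12-\varepsilon .
\]
\end{theorem}

\begin{proof}
Take $G$ and $\Sigma$ from Lemma \ref{majority}, and fix a small $\delta>0$.

Lines will be split by the classical device of a quadratic phase. Let $q$ be the continuous $2\pi$-periodic function equal to $y^2/(4\pi)$ on $[-\pi,\pi]$. For real $t$, let $e_n(t)$ be the $n$th Fourier coefficient of $e^{itq(y)}$. Then $e_0(0)=1$, and
\begin{equation}\label{Fresnel}
|e_n(t)|=|t|^{-1/2}+O\Big(\frac1{\delta|t|}\Big)\qquad\text{if }t\neq0,\ \ |n|\le(1-\delta)\frac{|t|}2 .
\end{equation}
Indeed, the Fresnel integral of $e^{i(ty^2/(4\pi)-ny)}$ over $\R$ has modulus $2\pi|t|^{-1/2}$. For $|y|\ge\pi$ the derivative of the phase is monotone and has modulus at least $\delta|t|/2$, so the tails contribute $O(1/(\delta|t|))$.

The vectors of $\Sigma$ are pairwise non-proportional. For each $\eta\in\Sigma$ we can therefore choose $v_\eta\in\R^d$ with
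\[
\eta\cdot v_\eta=0,\qquad\xi\cdot v_\eta\ne0\quad(\xi\in\Sigma\setminus\{\eta\}).
\]
Fix $\omega\in\R^d$ with rationally independent coordinates. For a large parameter $L$ put
\[
L_\xi=L\,\frac{(\xi\cdot\omega)^2}{|\widehat G(\xi)|^2}\prod_{\eta\ne\xi}|\xi\cdot v_\eta|,\qquad
t_{\xi\eta}=L_\eta\,\xi\cdot v_\eta,\qquad N_\xi=\prod_{\eta\ne\xi}|t_{\xi\eta}| ,
\]
where $\xi,\eta\in\Sigma$. With $\mu^2=L/\prod_{\eta\in\Sigma}L_\eta$, $\mu>0$, these definitions give
\begin{equation}\label{balance}
|\widehat G(\xi)|\,N_\xi^{-1/2}=\mu\,|\xi\cdot\omega|\qquad\text{for every }\xi\in\Sigma .
\end{equation}

Consider the continuous function
\[
W(\theta,y)=G\Big(\theta+\sum_{\eta\in\Sigma}L_\eta q(y_\eta)v_\eta\Big)
\]
on $\T^d\times\T^\Sigma$. It has mean zero and values in $[-1,1]$. Integrating first in $\theta$, we find
\[
\widehat W(\xi,n)=\widehat G(\xi)\prod_{\eta\in\Sigma}e_{n_\eta}(t_{\xi\eta}),\qquad\xi\in\Sigma .
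\]
Call $(\xi,n)$ \emph{selected} if $\xi\in\Sigma$, $n_\xi=0$, and $|n_\eta|\le(1-\delta)|t_{\xi\eta}|/2$ for $\eta\ne\xi$. We have $t_{\xi\xi}=0$, and all other $|t_{\xi\eta}|$ tend to infinity with $L$. By (\ref{Fresnel}) and (\ref{balance}), we can fix $L$ so large that every selected pair satisfies
\begin{equation}\label{size}
|\widehat W(\xi,n)|\ge(1-\delta)\mu|\xi\cdot\omega|,
\end{equation}
and each $\xi\in\Sigma$ occurs in at least $(1-\delta)^{|\Sigma|}N_\xi$ selected pairs.

Now choose $\omega'\in\R^\Sigma$ such that the coordinates of $(\omega,\omega')$ are rationally independent and $|n\cdot\omega'|\le\delta|\xi\cdot\omega|$ for all selected pairs. Put
\[
\kappa=\mu\frac{1-\delta}{1+\delta},\qquad f(x)=W(2\kappa\omega x,2\kappa\omega'x),\qquad k_{\xi,n}=\kappa|\xi\cdot\omega+n\cdot\omega'| ,
\]
and let $\mathcal K$ consist of the $k_{\xi,n}$ with $(\xi,n)$ selected. These numbers are positive and distinct, by rational independence and because $\Sigma\cap(-\Sigma)=\emptyset$. The Kronecker--Weyl theorem gives $\M f=0$ and, together with (\ref{size}),
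\[
|\widehat f(2k_{\xi,n})|=|\widehat W(\xi,n)|\ge\kappa(1+\delta)|\xi\cdot\omega|\ge k_{\xi,n}.
\]
On the other hand, $k_{\xi,n}\ge\kappa(1-\delta)|\xi\cdot\omega|$. Using (\ref{balance}) once more, we obtain
\[
\sum_{k\in\mathcal K}k^2\ge\frac{(1-\delta)^{|\Sigma|+4}}{(1+\delta)^2}\sum_{\xi\in\Sigma}|\widehat G(\xi)|^2 .
\]
Since $\Sigma$ does not depend on $\delta$, the right-hand side exceeds $1/2-\varepsilon$ for small $\delta$.
\end{proof}

\section{Main results}\label{main}

In this section $\Lambda\subset(0,\infty)$ is nonempty, and
\[
\sqrt\Lambda=\{\sqrt E:E\in\Lambda\},\qquad s(\Lambda)=\sum_{E\in\Lambda}E .
\]
Recall that $c(\Lambda)$ and $h_F$ are defined by (\ref{cost}) and (\ref{h}). We set $c(\Lambda)=\infty$ if no potential with Coulomb decay has $\Lambda\subset\EE(V)$.

\begin{theorem}\label{formula}
For every $\Lambda$,
\begin{equation}\label{main formula}
c(\Lambda)=\sup\left\{\frac{\sum_{k\in F}\lambda_kk}{h_F(\lambda)}:\ F\subset\sqrt\Lambda\text{ finite},\ \lambda\in[0,\infty)^F\setminus\{0\}\right\},
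\end{equation}
and
\begin{equation}\label{two sided}
2\,s(\Lambda)\le c(\Lambda)^2\le\frac{\pi^2}2\,s(\Lambda).
\end{equation}
If $C>c(\Lambda)$, there is a smooth real $V$, vanishing near $0$, with $|V(x)|\le C/x$ and $\EE(V)=\Lambda$. The self-adjoint boundary condition satisfied by the $L^2$ solution can be prescribed separately for each $E\in\Lambda$.

In particular, $\Lambda$ is the set of positive eigenvalues of a Schr\"odinger operator with a continuous potential that is $O(1/|x|)$ if and only if $s(\Lambda)<\infty$. This holds on the half-line, with any given self-adjoint boundary condition, and on the whole line.
\end{theorem}

\begin{proof}
Denote the right-hand side of (\ref{main formula}) by $\widetilde c$. The upper bound in Lemma \ref{on h}(2), with $\lambda_k=k$, gives $\widetilde c^{\,2}\ge2s(\Lambda)$. The lower bound there and the Cauchy--Schwarz inequality give $\widetilde c^{\,2}\le\pi^2s(\Lambda)/2$.

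Suppose that $C>\widetilde c$. Then $s(\Lambda)<\infty$, so $\Lambda$ is at most countable, and (\ref{hyp}) holds with $\gamma=C/\widetilde c>1$. Theorem \ref{construction} yields a potential with all the stated properties. Thus $c(\Lambda)\le\widetilde c$.

For the reverse inequality, let $\|V\|_*<\infty$ and $\Lambda\subset\EE(V)$. Fix $F$, $\lambda$ and $u\in C^1(\T^F)$, and write
\[
g_\varphi=g_{\lambda,\varphi,\nabla u(\varphi)},\qquad m=\max_\varphi\M|g_\varphi| .
\]
Let $\varphi_k,\rho_k$, $k\in F$, be the Pr\"ufer variables of real $L^2$ solutions, and put
\[
U(x)=\sum_{k\in F}\lambda_kk\,\rho_k(x)+u(\varphi(x)).
\]
By (\ref{Prufer}), $U'(x)=V(x)g_{\varphi(x)}(x)$.

The functions $|g_\varphi|$ are almost periodic and form a compact set in the uniform norm. Given $\varepsilon>0$, there is therefore $T$ such that each of them has average at most $m+\varepsilon$ over every interval of length $T$. Since $\varphi'(x)\to0$, the average of $|g_{\varphi(x)}(x)|$ over $[a,a+T]$ is at most $m+2\varepsilon$ for large $a$. Summing over consecutive intervals, we get
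\[
|U(x)|\le(\|V\|_*+\varepsilon)(m+2\varepsilon)\log x+O(1).
\]
By Lemma \ref{L2}(1), $U(x)\le-\left(\sum\lambda_kk\right)\log x+O(1)$. Hence $\sum\lambda_kk\le\|V\|_*m$. Taking the infimum over $u$ gives $\widetilde c\le\|V\|_*$. This proves (\ref{main formula}) and (\ref{two sided}).

The half-line statement is now immediate. On the whole line, an eigenfunction restricts to a nonzero $L^2$ solution on $(0,\infty)$, so $s(\Lambda)<\infty$ is necessary. Conversely, construct $V$ with $\EE(V)=\Lambda$ and the Dirichlet condition at every $E\in\Lambda$. Extend $V$ evenly and the solutions oddly. Each $E\in\Lambda$ is then an eigenvalue, and there are no other positive eigenvalues.
\end{proof}

The left inequality in (\ref{two sided}) is the bound (\ref{KLS}) of \cite{KLS}. The next theorem says that it is sharp.

\begin{theorem}\label{sharp}
For every $C>0$ and $\varepsilon>0$ there is a smooth real potential with $|V(x)|\le C/x$ whose Dirichlet operator on the half-line has finitely many positive eigenvalues $E_n$, and
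\[
\sum_nE_n>\Big(\frac12-\varepsilon\Big)C^2 .
\]
\end{theorem}

\begin{proof}
We may assume $\varepsilon<1/2$. Take $f$ and $\mathcal K$ from Theorem \ref{flat}. For $0<C'<C$ let $\Lambda=\{(C'k)^2:k\in\mathcal K\}$. Lemma \ref{on h}(1), applied to $f(C'x)$, gives
\[
C'h_F(\lambda)\ge\sum_{\nu\in F}\lambda_\nu\nu\qquad\text{for all }F\subset\sqrt\Lambda .
\]
So $c(\Lambda)\le C'<C$, and Theorem \ref{formula} applies. If $C'$ is close to $C$, then $s(\Lambda)>(1/2-\varepsilon)C^2$.
\end{proof}

In the absence of odd relations the function $u$ in (\ref{h}) is not needed, and the constants can be improved.

\begin{theorem}\label{generic}
If $\sqrt\Lambda$ has no odd relations, then (\ref{main formula}) holds with
\[
h_F(\lambda)=\max_{\varphi}\M\Big|\sum_{k\in F}\lambda_k\sin(2kx+\varphi_k)\Big|,
\]
and $c(\Lambda)^2\le\pi s(\Lambda)$. If $\sqrt\Lambda$ is rationally independent, then
\begin{equation}\label{independent}
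\frac{\pi^2}4\,s(\Lambda)\le c(\Lambda)^2\le\pi\,s(\Lambda),
\end{equation}
and neither constant can be improved within this class.
\end{theorem}

\begin{proof}
The first statement follows from Lemma \ref{on h}(3). In the independent case, Lemma \ref{on h}(4) gives $h_F(\lambda)\le2|\lambda|/\pi$, and the choice $\lambda_k=k$ yields the left inequality in (\ref{independent}). It is an equality when $\Lambda$ is a single point.

Now let $\sqrt\Lambda=F$ consist of $N$ rationally independent numbers in $[1,1+1/N]$, and take all $\lambda_k=1$. By Lemma \ref{on h}(4) and the central limit theorem, $h_F(\lambda)=(1+o(1))\sqrt{N/\pi}$. Hence $c(\Lambda)^2\ge(\pi+o(1))N$, while $s(\Lambda)=(1+o(1))N$.
\end{proof}

For one point, (\ref{main formula}) returns the known threshold $\pi\sqrt E/2$. The left inequality in (\ref{independent}) extends it: rationally independent wave numbers obey $\sum E\le4\|V\|_*^2/\pi^2$. The excess of $1/2$ over $4/\pi^2$ in Theorem \ref{sharp} is thus due entirely to integer relations.

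Two points are not settled here. The best constant on the right of (\ref{two sided}), over all sets $\Lambda$, lies between $\pi$ and $\pi^2/2$, and we have not determined it. Nor do we decide for which $\Lambda$ the infimum in (\ref{cost}) is attained.

\end{document}
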